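\documentclass[a4paper,oneside,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage{amsmath,amsthm,amssymb,dsfont,enumitem}
\usepackage[hidelinks]{hyperref}

\swapnumbers
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{kor}[thm]{Corollary}
\theoremstyle{remark} \newtheorem{bem}[thm]{Remark}
\theoremstyle{definition} \newtheorem{bsp}[thm]{Example}

\DeclareMathOperator{\tr}{tr}
\newcommand{\I}{\mathds{1}}
\newcommand{\R}{\mathds{R}}
\newcommand{\E}{\mathds{E}}
\newcommand{\PP}{\mathds{P}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Harnack inequalities for L\'evy-type operators]{Harnack inequalities for L\'evy-type operators of arbitrarily varying order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Bass and Kassmann proved the Harnack inequality for non-local operators whose jump density lies between multiples of $|y|^{-d-\alpha}$ and $|y|^{-d-\beta}$, provided that $\beta-\alpha<1$. We remove this restriction. More generally, we obtain elliptic, boundary and parabolic Harnack inequalities for L\'evy-type operators with measurable coefficients, which may have a drift and a degenerate diffusion part. The main assumption is a Dini condition on the distance which the process travels before its first jump of size at least $r$. Counterexamples with continuous coefficients show that this condition is sharp.
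\end{abstract}
\maketitle

\section{Introduction}

Let $(X_t)_{t\ge0}$ be a strong Markov process in $\R^d$ associated with a L\'evy-type operator
\begin{equation}\label{op}
\begin{aligned}
Af(x)&=b(x)\cdot\nabla f(x)+\frac12\tr\big(Q(x)\nabla^2f(x)\big)\\
&\quad+\int_{y\ne0}\big(f(x+y)-f(x)-\nabla f(x)\cdot y\I_{(0,1)}(|y|)\big)\,n(x,y)\,dy.
\end{aligned}
\end{equation}
Here $Q(x)$ is symmetric and positive semi-definite, and $n\ge0$. Throughout, the coefficients are Borel measurable and satisfy
\begin{equation}\label{bdd}
|b(x)|+\tr Q(x)+\int\min\{1,|y|^2\}\,n(x,y)\,dy\le M,\qquad x\in\R^d,
\end{equation}
for some $M\ge1$. We ask whether the functions $f\ge0$ which are harmonic in a ball $B(x_0,R)$ satisfy the Harnack inequality
\begin{equation}\label{harnack}
\sup_{B(x_0,R/2)}f\le C\inf_{B(x_0,R/2)}f .
\end{equation}

For pure jump operators with $n(x,y)=n(x,-y)\asymp|y|^{-d-\alpha}$ this is a theorem of Bass \& Levin \cite{BL}; see \cite{CS,KL,SV} for extensions. Much less is known if the upper and the lower bound for $n$ are of different order. Bass \& Kassmann \cite{BK} considered $b=0$, $Q=0$ and kernels with
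\begin{gather}
M^{-1}|y|^{-d-\alpha}\le n(x,y)\le M|y|^{-d-\beta},\qquad 0<|y|\le2,\label{bk}\\
n(x,z-x)\le M\,n(x',z-x'),\qquad |x-x'|\le1,\quad |z-x|\ge1,\quad |z-x'|\ge1,\label{tail}
\end{gather}
where $0<\alpha<\beta<2$. They proved \eqref{harnack} under the condition $\beta-\alpha<1$, and they showed that $C$ has to depend on $R$. To the best of our knowledge, the case $\beta-\alpha\ge1$ has remained open. It is settled in Corollary~\ref{cor-bk} below.

The related results which we know of need additional structure. For symmetric Dirichlet forms with the bounds \eqref{bk}, Barlow, Bass, Chen \& Kassmann \cite{BBCK} obtained a parabolic Harnack inequality, and they found that harmonic functions can be discontinuous. Foondun \cite{Foo} treats operators with a uniformly elliptic diffusion part; see also the recent preprint \cite{diff}, which uses the Aleksandrov--Bakelman--Pucci estimate. Bogdan, Kumagai \& Kwa\'snicki \cite{BKK} prove a boundary Harnack inequality in arbitrary open sets, assuming duality, the strong Feller property and off-diagonal boundedness of the Green function. Ros-Oton \& Serra \cite{RS} and Cao \& Chen \cite{CC} do without duality, but in their settings a single scale function governs both the jumps and the exit times from balls.

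Our approach comes from the interior Schauder estimates of K\"uhn \cite{K}. In order to localize a global estimate for an operator without scaling, she works on two scales. Inside a ball of radius $\delta$ she passes to increments of a much smaller size. This makes the localization error small and costs a large power of $1/\delta$ in front of a weaker norm. A supremum norm weighted with the distance to the boundary then absorbs the error, whatever that power is. We apply this scheme to an $L^1$--$L^\infty$ estimate. After the first jump of size at least $r$, the position of the process has a density which is bounded by a power of $1/r$. We localize this fact to a ball which the process is unlikely to leave before that jump.

To measure how large this ball must be, set
\begin{gather*}
N_r(x):=\int_{|y|\ge r}n(x,y)\,dy,\qquad v_r(x):=\tr Q(x)+\int_{|y|<r}|y|^2\,n(x,y)\,dy,\\
b_r(x):=b(x)+\int y\big(\I_{(0,r)}(|y|)-\I_{(0,1)}(|y|)\big)\,n(x,y)\,dy,
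\end{gather*}
and $N(r):=\inf_xN_r(x)$. Fix a ball $B=B(x_0,R)$ and write $B_s:=B(x_0,sR)$. We work with the following conditions.
\begin{enumerate}[label=\upshape(C\arabic*),ref=\upshape C\arabic*]
\item\label{C1} There are constants $\Lambda\ge1$, $m\ge0$ and a Borel function $k\ge0$ such that
\[
k(z)\le n(x,z-x)\le\Lambda\max\Big\{1,\frac{R}{|z-x|}\Big\}^m k(z),\qquad x\in B,\ z\in\R^d\setminus\{x\},
\]
and $\kappa:=\int_{\R^d}k(z)\,dz$ satisfies $0<\kappa\le\Lambda\int_{B^c}k(z)\,dz<\infty$.
\item\label{C2} There is a non-decreasing function $\omega:(0,1]\to(0,\infty)$ with $\int_0^1\omega(s)\,\frac{ds}s<\infty$ such that $\ell(r):=R\,\omega(r/R)$ satisfies
\[
|b_r(x)|\le\ell(r)N_r(x)\quad\text{and}\quad v_r(x)\le\ell(r)^2N_r(x),\qquad x\in B,\ 0<r\le R.
\]
\item\label{C3} $N_r(x)\ge\kappa/\omega(r/R)$ for all $x\in B$ and $0<r\le R$.
\end{enumerate}

\begin{bem}
\begin{enumerate}
\item The exponent $m$ is arbitrary, so \eqref{C1} does not fix the order of $A$.
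\item One waits a time of order $1/N_r$ for a jump of size at least $r$. Meanwhile the process moves by about $|b_r|/N_r+\sqrt{v_r/N_r}$. Thus $\ell(r)$ bounds a mean free path. For symmetric stable-like operators one can take $\ell(r)=cr$. Condition \eqref{C2} allows free paths as long as $|\log r|^{-1-\eps}$.
\item Condition \eqref{C3} is the corresponding bound for the waiting time. It is needed only in the parabolic case.
\end{enumerate}
\end{bem}

The notions of solution which appear in our results are explained in Section~\ref{def}. We put
\[
I(f):=\int_{\R^d}f(z)k(z)\,dz .
\]

\begin{thm}\label{main}
Let $(X_t)_{t\ge0}$ be associated with $A$, and assume \eqref{C1}, \eqref{C2}. There is a constant $C$, depending only on $d$, $\Lambda$, $m$ and $\omega$, with the following properties.
\begin{enumerate}
\item Every $f\ge0$ which is regular harmonic in $B$ satisfies \eqref{harnack}.
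\item Let $U\subseteq B$ be any open set. If $f\ge0$ is regular harmonic in $U$ and vanishes on $B\setminus U$, then
\begin{equation}\label{factor}
C^{-1}I(f)\,\E^x\tau_U\le f(x)\le C\,I(f)\,\E^x\tau_U,\qquad x\in U\cap B_{1/2}.
\end{equation}
In particular, any two such functions $f,g$ satisfy the boundary Harnack inequality $f(x)g(y)\le C^4f(y)g(x)$ for $x,y\in U\cap B_{1/2}$.
\end{enumerate}
\end{thm}

\begin{kor}\label{cor-bk}
Assume \eqref{bdd}, \eqref{tail} and
\[
M^{-1}|y|^{-d-\alpha}\le n(x,y)\le M|y|^{-m},\qquad x\in\R^d,\ 0<|y|\le2,
\]
for some $\alpha>0$ and $m>0$. Then \eqref{C1}--\eqref{C3} hold on every ball of radius $R\le\frac12$, and Theorem~\ref{main} holds with
\[
C=c(d,\alpha,m,M)\,R^{-q},\qquad q:=4m+2+2m/\alpha .
\]
In particular, the Harnack inequality of Bass \& Kassmann is valid for all $0<\alpha\le\beta<2$.
\end{kor}

\begin{bem}
\begin{enumerate}
\item In Corollary~\ref{cor-bk}, $b$ and $Q$ are only required to be bounded. Inequality \eqref{harnack} extends to $R>\frac12$ by chaining balls.
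\item We do not claim that the exponent $q$ is optimal. The assumption $\alpha>0$ cannot be replaced by $\alpha=0$ if $d\ge2$, cf.\ Example~\ref{ex-zero}.
\item If $\Lambda$, $m$ and $\omega$ do not depend on $R$, then Theorem~\ref{main} is scale invariant. This happens for symmetric kernels of order zero, cf.\ Corollary~\ref{ex-scale}.
\end{enumerate}
\end{bem}

The Harnack inequality does not depend on the existence of a process, nor on linearity. The next theorem covers Bellman and Isaacs equations with a degenerate second order part.

\begin{thm}\label{visc}
Let $(A^\iota)_\iota$ be a family of operators of the form \eqref{op} which satisfy \eqref{C1}, \eqref{C2} with the same $k,\Lambda,m,\omega$. Let $f\ge0$ be a bounded Borel function which is continuous in $B$, and let $\eps\ge0$. If
\[
\sup_\iota A^\iota f\ge-\eps\quad\text{and}\quad\inf_\iota A^\iota f\le\eps\qquad\text{in }B
\]
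in the viscosity sense, then $\sup_{B_{1/2}}f\le C(\inf_{B_{1/2}}f+\eps/\kappa)$ with $C=C(d,\Lambda,m,\omega)$.
\end{thm}

We also obtain a non-divergence counterpart of the parabolic Harnack inequality from \cite{BBCK}.

\begin{thm}\label{para}
Let $(X_t)_{t\ge0}$ be associated with $A$, assume \eqref{C1}--\eqref{C3}, and let $h>0$. If $u:[0,4h]\times\R^d\to[0,\infty)$ is bounded and caloric in $B$, then
\[
\sup_{[h,2h]\times B_{1/2}}u\le C\inf_{[3h,4h]\times B_{1/2}}u,\qquad C=C(d,\Lambda,m,\omega,\kappa h).
\]
\end{thm}

Our last theorem shows that the Dini condition is sharp. Let $j:(0,\infty)\to(0,\infty)$ be continuous and non-increasing, with $\int\min\{1,|y|^2\}j(|y|)\,dy<\infty$ and $j(r)\le Mj(r+1)$ for $r\ge1$. Denote by $J$ the L\'evy generator \eqref{op} with $b=0$, $Q=0$ and $n(x,y)=j(|y|)$.

\begin{thm}\label{sharp}
Let $d\ge2$, and let $N(r)=\int_{|y|\ge r}j(|y|)\,dy$ be regularly varying at $0$. Consider one of the two cases
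\begin{enumerate}[label=\upshape(\alph*)]
\item $A=b(x)\cdot\nabla+J$ and $\theta:=1$,
\item $A=\frac12\tr(Q(x)\nabla^2)+J$ and $\theta:=\frac12$.
\end{enumerate}
The Harnack inequality holds on all balls of radius $R\le\frac12$, for every bounded coefficient $b$ resp.\ $Q$, if and only if
\begin{equation}\label{test}
\int_0^1\frac{dr}{r\,N(r)^\theta}<\infty .
\end{equation}
More precisely, \eqref{test} implies \eqref{C1} and \eqref{C2}. If \eqref{test} fails, then there is a continuous coefficient, of arbitrarily small supremum norm, such that \eqref{harnack} fails for every associated process on every ball $B(0,R)$, $R\le\frac12$.
\end{thm}

Section~\ref{def} fixes the terminology and Section~\ref{p} contains the proofs. Particular classes of operators are discussed in Section~\ref{ex}.

\section{Definitions}\label{def}

We write $B(x,r)$ for open balls, $\|f\|_{\infty,U}:=\sup_U|f|$ and $s\wedge t:=\min\{s,t\}$. The letter $c$ stands for a constant which may change from line to line. For $r>0$ we split off the large jumps,
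\begin{equation}\label{split}
A\varphi(x)=A_r\varphi(x)+\int_{|y|\ge r}\big(\varphi(x+y)-\varphi(x)\big)\,n(x,y)\,dy,
\end{equation}
where
\begin{align*}
A_r\varphi(x)&:=b_r(x)\cdot\nabla\varphi(x)+\frac12\tr\big(Q(x)\nabla^2\varphi(x)\big)\\
&\qquad+\int_{|y|<r}\big(\varphi(x+y)-\varphi(x)-\nabla\varphi(x)\cdot y\big)\,n(x,y)\,dy.
\end{align*}

\emph{Processes:} A conservative strong Markov process $(X_t,\PP^x)$ with c\`adl\`ag paths and the usual augmented filtration is \emph{associated with $A$} if each $\PP^x$ solves the $(A,C_c^\infty(\R^d))$-martingale problem started at $x$. We do not assume that this problem is well-posed. An associated process exists if $A$ maps $C_c^\infty(\R^d)$ to continuous functions vanishing at infinity, cf.\ \cite[Section 4.5]{EK} and \cite{K2}. Because of \eqref{bdd}, \emph{Dynkin's formula}
\[
\E^x\varphi(X_\sigma)-\varphi(x)=\E^x\int_0^\sigma A\varphi(X_s)\,ds
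\]
holds for all $\varphi\in C_b^2(\R^d)$ and all integrable stopping times $\sigma$. By \cite[Theorems II.2.42 and II.1.8]{JS} we also have the \emph{L\'evy system formula}
\begin{equation}\label{ls}
\E^x\sum_{s\le\sigma,\;X_s\ne X_{s-}}F(s,X_{s-},X_s)=\E^x\int_0^\sigma\!\!\int F(s,X_s,z)\,n(X_s,z-X_s)\,dz\,ds
\end{equation}
for all measurable $F\ge0$ and all stopping times $\sigma$.

\emph{Harmonic functions:} Let $U$ be an open set whose exit time $\tau_U:=\inf\{t\ge0;X_t\notin U\}$ is almost surely finite. A universally measurable function $f:\R^d\to[0,\infty)$ is \emph{regular harmonic in $U$} if $f(x)=\E^xf(X_{\tau_U})$ for $x\in U$. The strong Markov property then gives
\begin{equation}\label{mv}
f(x)=\E^xf(X_\sigma)\qquad\text{for all stopping times }\sigma\le\tau_U.
\end{equation}
If $f\ge0$ is bounded and $f(X_{t\wedge\tau_U})$ is a martingale under each $\PP^x$, as in \cite{BK}, then $f$ is regular harmonic; just let $t\to\infty$. Similarly, a measurable function $u\ge0$ is \emph{caloric in $B$} if $u(t,x)=\E^xu(t-\sigma,X_\sigma)$ holds for all $t$, all $x\in B$ and $\sigma=t\wedge\tau_B$. The identity then holds for all stopping times $\sigma\le t\wedge\tau_B$.

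\emph{Viscosity solutions:} We say that $\sup_\iota A^\iota f\ge-\eps$ in $B$ if
\[
\sup_\iota\Big(A_r^\iota\varphi(z)+\int_{|y|\ge r}\big(f(z+y)-f(z)\big)\,n^\iota(z,y)\,dy\Big)\ge-\eps
\]
whenever $\varphi\in C^2(\R^d)$, $\overline{B(z,r)}\subseteq B$, and the maximum of $f-\varphi$ over $B(z,r)$ is attained at $z$. The inequality $\inf_\iota A^\iota f\le\eps$ is defined in the same way, using minima.

The following lemma is needed only for Theorem~\ref{sharp}. It is proved in the appendix.

\begin{lem}\label{slow}
Let $j$ and $N$ be as in Theorem~\ref{sharp}, and let $N$ be slowly varying at $0$.
\begin{enumerate}
\item For $r\le1$ we have $N(r)\le cr^{-1/4}$, $\;0\le-rN'(r)\le cN(r)$ and $\int_{|y|<r}|y|^2j(|y|)\,dy\le cr$.
\item $D(s):=\int\min\{(|y|/s)^2,(s/|y|)^{1/2}\}\,j(|y|)\,dy$ satisfies $D(s)/N(s)\to0$ as $s\to0$.
\end{enumerate}
\end{lem}

\section{Proofs}\label{p}

Up to the end of the proof of Theorem~\ref{para} we assume \eqref{C1} and \eqref{C2}. Fix $\chi\in C_c^\infty(\R^d)$ with $\I_{B_{1/2}}\le\chi\le\I_{B_{5/8}}$ and $R|\nabla\chi|+R^2|\nabla^2\chi|\le c(d)$. By \eqref{C1} we have $N_R\le\Lambda\kappa$ on $B$. Hence \eqref{split} with $r=R$ and \eqref{C2} give
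\begin{equation}\label{cut}
|A\chi|\le c\Big(N_R+\frac{|b_R|}R+\frac{v_R}{R^2}\Big)\le c_1\kappa\quad\text{on }B,\qquad c_1:=c(d)\Lambda(1+\omega(1))^2\ge1.
\end{equation}
We will also use the following consequence of \eqref{C1}: if $f\ge0$, $x\in B$ and $r\le R$, then
\begin{equation}\label{glob}
\int_{|y|\ge r}f(x+y)\,n(x,y)\,dy\le\Lambda(R/r)^mI(f).
\end{equation}

\begin{lem}\label{exit}
We have $\E^x\tau_B\le\Lambda/\kappa$ for all $x$. If $x\in B_{1/2}$ and $\sigma\le\tau_B$ is a stopping time, then
\begin{equation}\label{leave}
\PP^x(X_\sigma\notin B_{5/8})\le c_1\kappa\,\E^x\sigma .
\end{equation}
\end{lem}

\begin{proof}
Up to time $\tau_B$ at most one jump lands in $B^c$. Thus \eqref{ls} and \eqref{C1} yield $1\ge\E^x\tau_B\int_{B^c}k\ge\E^x\tau_B\cdot\kappa/\Lambda$. The probability in \eqref{leave} is at most $\chi(x)-\E^x\chi(X_\sigma)$, and we apply Dynkin's formula and \eqref{cut}.
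\end{proof}

The next lemma controls the localization error. Set
\[
T_r:=\inf\{t>0;|X_t-X_{t-}|\ge r\},\qquad\vartheta(r,\delta):=\frac{2\ell(r)}\delta+\frac{\ell(r)^2}{\delta^2}.
\]

\begin{lem}\label{free}
Let $B(x,\delta+r)\subseteq B$, and let $\sigma\le T_r\wedge\tau_{B(x,\delta)}$ be a stopping time. Then $X_\sigma\in B(x,\delta+r)$ $\PP^x$-almost surely on $\{\sigma<T_r\}$, and
\[
\E^x\int_0^\sigma N_r(X_s)\,ds\le1,\qquad\PP^x\big(\sigma<T_r,\ |X_\sigma-x|\ge\delta\big)\le\vartheta(r,\delta).
\]
\end{lem}

\begin{proof}
The first assertion holds because $|X_{\sigma-}-x|\le\delta$. For measurable $g\ge0$, formula \eqref{ls} gives
\begin{equation}\label{first}
\E^x\big[g(X_\sigma);\sigma=T_r\big]=\E^x\int_0^\sigma\!\!\int_{|y|\ge r}g(X_s+y)\,n(X_s,y)\,dy\,ds.
\end{equation}
The choice $g=1$ proves the second assertion. Now take $0\le\varphi\in C_b^2(\R^d)$ with $\varphi(z)=|z-x|^2/\delta^2$ on $B(x,\delta+r)$. By \eqref{C2},
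\begin{equation}\label{parab}
A_r\varphi(z)=\frac{2b_r(z)\cdot(z-x)+v_r(z)}{\delta^2}\le\vartheta(r,\delta)N_r(z),\qquad z\in B(x,\delta).
\end{equation}
We subtract \eqref{first} with $g=\varphi$ from Dynkin's formula and use \eqref{split}:
\[
\E^x\big[\varphi(X_\sigma);\sigma<T_r\big]=\E^x\int_0^\sigma(A_r\varphi-N_r\varphi)(X_s)\,ds\le\vartheta(r,\delta)\,\E^x\int_0^\sigma N_r(X_s)\,ds\le\vartheta(r,\delta).
\]
This proves the last assertion, since $\varphi(X_\sigma)\ge1$ on the event in question.
\end{proof}

We turn to the absorption argument. The two scales are
\[
r_i:=2^{-i}R\quad\text{and}\quad\delta_i:=3\cdot2^{m+2}\ell(r_i),\qquad i\ge0,
\]
so that $\vartheta(r_i,\delta_i)\le2^{-m-2}$. The Dini condition in \eqref{C2} says that $\sum_i\delta_i<\infty$. Let $i_0$ be the smallest index with $\sum_{i\ge i_0}(\delta_i+r_i)\le R/4$, and define
\[
V_i:=B\Big(x_0,R-\sum_{l\ge i}(\delta_l+r_l)\Big),\qquad i\ge i_0.
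\]
Then $B_{3/4}\subseteq V_i\subseteq B$, and $\overline{B(x,\delta_i+r_i)}\subseteq V_{i+1}$ for all $x\in V_i$.

\begin{prop}\label{absorb}
Let $f:B\to[0,\infty)$ be bounded and let $K\ge0$. Assume that
\begin{equation}\label{step}
f(x)\le K(R/r)^m+\vartheta(r,\delta)\|f\|_{\infty,B(x,\delta+r)}\qquad\text{whenever }\overline{B(x,\delta+r)}\subseteq B.
\end{equation}
Then $\|f\|_{\infty,B_{3/4}}\le2^{i_0m+1}K$.
\end{prop}

\begin{proof}
The weighted norm $|f|_*:=\sup_{i\ge i_0}2^{-im}\|f\|_{\infty,V_i}$ is finite. Taking $r=r_i$ and $\delta=\delta_i$ in \eqref{step}, we get
\[
\|f\|_{\infty,V_i}\le2^{im}K+2^{-m-2}\|f\|_{\infty,V_{i+1}}.
\]
Hence $|f|_*\le K+\frac14|f|_*$, and so $|f|_*\le2K$.
\end{proof}

If $\omega$ is a power, then the weight in $|f|_*$ is comparable to a power of the distance to $\partial B$, as in \cite[Section 3]{K}. The use of a general summable sequence of radii goes back to Domar's work on subharmonic functions \cite{Dom}. The form of \eqref{factor} and Step~2 below follow \cite{BKK0,BKK}.

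\begin{proof}[Proof of Theorem~\ref{main}]
Let $f$ and $U$ be as in the second assertion; the first one concerns $U=B$. The functions $x\mapsto\E^x\min\{f(X_{\tau_U}),L\}$ satisfy the same assumptions and increase to $f$ as $L\to\infty$. We may therefore assume that $f$ is bounded.

\textbf{Step 1:} $\|f\|_{\infty,B_{3/4}}\le c_2I(f)/\kappa$, where $c_2:=2^{i_0m+1}\Lambda^2$.

By Proposition~\ref{absorb} it is enough to check \eqref{step} with $K=\Lambda^2I(f)/\kappa$. This is trivial if $x\notin U$. For $x\in U$ set $\sigma:=T_r\wedge\tau_{U\cap B(x,\delta)}$. By \eqref{mv},
\[
f(x)=\E^x[f(X_\sigma);\sigma=T_r]+\E^x[f(X_\sigma);\sigma<T_r].
\]
In view of \eqref{first}, \eqref{glob} and Lemma~\ref{exit}, the first term is at most $\Lambda(R/r)^mI(f)\cdot\Lambda/\kappa$. If $\sigma<T_r$ and $|X_\sigma-x|<\delta$, then $X_\sigma\in B\setminus U$ and $f(X_\sigma)=0$. Therefore Lemma~\ref{free} bounds the second term by $\vartheta(r,\delta)\|f\|_{\infty,B(x,\delta+r)}$.

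\textbf{Step 2:} $f(x)\le(c_1c_2+8^m\Lambda)\,I(f)\,\E^x\tau_U$ for $x\in U\cap B_{1/2}$.

We use \eqref{mv} with $\sigma:=\tau_{U\cap B_{5/8}}$. If $X_\sigma\in B_{5/8}$, then $f(X_\sigma)=0$. By Step~1 and \eqref{leave},
\[
\E^x[f(X_\sigma);X_\sigma\in B_{3/4}\setminus B_{5/8}]\le c_1c_2I(f)\,\E^x\sigma .
\]
The event $\{X_\sigma\notin B_{3/4}\}$ requires a jump of size at least $R/8$ at time $\sigma$. By \eqref{ls} and \eqref{glob} it contributes at most $8^m\Lambda I(f)\,\E^x\sigma$.

\textbf{Step 3:} $I(f)\,\E^x\tau_U\le2(1+\Lambda)f(x)$ for $x\in U$.

We thin out the jumps so that their intensity becomes $k$. Let $p(w,z):=k(z)/n(w,z-w)$ if $w\in B$, $z\ne w$ and $k(z)>0$, and $p(w,z):=0$ otherwise. By \eqref{C1}, $0\le p\le1$. Define
\[
H_t:=\sum_{s\le t\wedge\tau_U}p(X_{s-},X_s),\qquad S_\lambda:=\inf\{t\ge0;H_t>\lambda\}.
\]
Formula \eqref{ls} shows that
\begin{equation}\label{EH}
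\E^xH_\sigma=\kappa\,\E^x(\sigma\wedge\tau_U)<\infty
\end{equation}
for every stopping time $\sigma$. Thus $H$ is finite, non-decreasing and right-continuous. Each $S_\lambda$ is a stopping time, and either $S_\lambda\le\tau_U$ or $S_\lambda=\infty$. If $s$ is a jump time of $H$, then $S_\lambda=s$ for all $\lambda\in[H_{s-},H_s)$. These intervals are disjoint, and they are contained in $[0,2]$ as long as $s\le S_1$. Consequently,
\begin{equation}\label{layer}
\sum_{s\le S_1}G(s)(H_s-H_{s-})\le\int_0^2G(S_\lambda)\I_{\{S_\lambda\le\tau_U\}}\,d\lambda
\end{equation}
for every measurable $G\ge0$. Choose $G(s)=f(X_s)$ and take expectations. Using \eqref{ls} on the left and \eqref{mv} with $\sigma=S_\lambda\wedge\tau_U$ on the right, we find
\[
I(f)\,\E^x(S_1\wedge\tau_U)\le2f(x).
\]
Since $H_{S_1}\ge1$ on $\{S_1<\tau_U\}$, it follows from \eqref{EH} that $\PP^x(S_1<\tau_U)\le\kappa\,\E^x(S_1\wedge\tau_U)$. The strong Markov property and Lemma~\ref{exit} now give
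\[
\E^x\tau_U\le\E^x(S_1\wedge\tau_U)+\frac\Lambda\kappa\,\PP^x(S_1<\tau_U)\le(1+\Lambda)\,\E^x(S_1\wedge\tau_U).
\]

\textbf{Conclusion:} Steps 2 and 3 prove \eqref{factor}. Now let $U=B$ and $x\in B_{1/2}$. By \eqref{leave} we have $c_1\kappa\,\E^x\tau_B\ge1$, and so Steps 1 and 3 yield $\|f\|_{\infty,B_{1/2}}\le2(1+\Lambda)c_1c_2f(x)$. Both assertions hold with
\begin{equation}\label{const}
C=c(d,m)\,\Lambda^4(1+\omega(1))^2\,2^{i_0m},
\end{equation}
and $i_0$ depends only on $m$ and $\omega$.
\end{proof}

For viscosity solutions the maximum principle takes the place of the stopping times. Splitting the integral at a free radius at a maximum point is familiar from \cite{CV}. The second half of the following proof is the known argument for the non-local weak Harnack inequality, cf.\ \cite{FR,RS}.

\begin{proof}[Proof of Theorem~\ref{visc}]
We check \eqref{step} with $K=\Lambda^2(I(f)+\eps)/\kappa$, and we may assume $f(x)>0$. Let $L:=\|f\|_{\infty,B(x,\delta+r)}$ and $\varphi(z):=L|z-x|^2/\delta^2$. The maximum of $f-\varphi$ over $\overline{B(x,\delta+r)}$ is at least $f(x)>0$. It is therefore attained at a point $z\in B(x,\delta)$, and $f(z)\ge f(x)$. By \eqref{parab} and \eqref{glob}, for every $\eps'>\eps$ there is some $\iota$ with
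\[
-\eps'\le N^\iota_r(z)\big(\vartheta(r,\delta)L-f(z)\big)+\Lambda(R/r)^mI(f).
\]
As $B(z,r)\subseteq B$, we have $N_r^\iota(z)\ge\int_{B^c}k\ge\kappa/\Lambda$. This proves \eqref{step}, and Proposition~\ref{absorb} gives
\begin{equation}\label{vsup}
\|f\|_{\infty,B_{3/4}}\le c_2(I(f)+\eps)/\kappa .
\end{equation}

Next let $t\ge0$ be the largest number with $f\ge t\chi$. Then $t\le\inf_{B_{1/2}}f$, and by compactness $f(z)=t\chi(z)$ at some $z\in\overline{B_{5/8}}$. We use $t\chi$ as a test function. For small $r>0$ and $\eps'>\eps$ there is some $\iota$ with
\begin{align*}
\eps'&\ge tA^\iota\chi(z)+\int_{|y|\ge r}(f-t\chi)(z+y)\,n^\iota(z,y)\,dy\\
&\ge-c_1\kappa t+\int_{|w-z|\ge r}(f-t\chi)(w)k(w)\,dw.
\end{align*}
Letting $r\to0$ and $\eps'\to\eps$, we obtain $I(f)\le(c_1+1)\kappa t+\eps$. Together with \eqref{vsup} this is the claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{para}]
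Let $L\ge3$ be the smallest integer with $12(c_1+1)\kappa h\le L$. Any interval from a point of $[h,2h]$ to a point of $[3h,4h]$ splits into $L$ intervals of equal length $a\in[h/L,3h/L]$. It is therefore enough to prove
\begin{equation}\label{one}
u(t,x)\le c\,u(t+a,x'),\qquad x,x'\in B_{1/2},\quad h\le t\le4h-a,
\end{equation}
for such $a$. Note that $a\le t$ and $2a(c_1+1)\kappa\le\frac12$. Put $\bar I:=\int_{t-a}^tI(u(s,\cdot))\,ds$.

We first bound $u(t,x)$ by $\bar I$. Set $\eta_i:=2^{m+2}\omega(2^{-i})/\kappa$, choose $i_1\ge i_0$ with $\sum_{i\ge i_1}\eta_i\le h/L$, and let
\[
Z_i:=\Big[t-a+\sum_{l\ge i}\eta_l,\;t\Big]\times V_i,\qquad i\ge i_1.
\]
For $(s,z)\in Z_i$ we have $u(s,z)=\E^zu(s-\sigma,X_\sigma)$ with $\sigma:=T_{r_i}\wedge\tau_{B(z,\delta_i)}\wedge\eta_i$. By \eqref{ls} and \eqref{glob}, the event $\{\sigma=T_{r_i}\}$ contributes at most $\Lambda2^{im}\bar I$. On its complement $(s-\sigma,X_\sigma)\in Z_{i+1}$, and either $|X_\sigma-z|\ge\delta_i$ or $\sigma=\eta_i$. Lemma~\ref{free} and \eqref{C3} give $\E^z\sigma\le\omega(2^{-i})/\kappa$ and
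\[
\PP^z(\sigma<T_{r_i})\le\vartheta(r_i,\delta_i)+\frac{\E^z\sigma}{\eta_i}\le2^{-m-1}.
\]
Hence $\|u\|_{\infty,Z_i}\le\Lambda2^{im}\bar I+2^{-m-1}\|u\|_{\infty,Z_{i+1}}$. Absorbing the last term as in Proposition~\ref{absorb}, we get $u(t,x)\le2^{i_1m+1}\Lambda\bar I$.

For the lower bound we apply \eqref{layer} with $U=B$ and $G(s)=u(t+a-s,X_s)\I_{\{s\le2a\}}$. Taking expectations gives
\[
\int_0^{2a}\PP^{x'}(S_1\wedge\tau_B>s)\,I(u(t+a-s,\cdot))\,ds\le2u(t+a,x').
\]
By \eqref{EH} and \eqref{leave}, $\PP^{x'}(S_1\wedge\tau_B\le2a)\le2a(1+c_1)\kappa\le\frac12$. Thus $\bar I\le4u(t+a,x')$, and \eqref{one} follows.
\end{proof}

For Corollary~\ref{cor-bk} and Theorem~\ref{sharp} we need explicit criteria for \eqref{C1}--\eqref{C3}.

\begin{lem}\label{crit}
Assume \eqref{bdd}, \eqref{tail} and $M^{-1}\le n(x,y)\le M|y|^{-m}$ for $0<|y|\le2$. Let $R\le\frac12$. Then \eqref{C1} holds with $\Lambda=cR^{-m}$, where $c=c(d,m,M)$. Moreover:
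\begin{enumerate}
\item\label{crit-i} If $\int_0^1N(r)^{-1/2}\,\frac{dr}r<\infty$, then \eqref{C2} and \eqref{C3} hold with $\omega(s)=cR^{-1}N(s)^{-1/2}$.
\item\label{crit-ii} Let $n(x,y)=n(x,-y)$, and let $v_r(x)\le cr^{\eps}$ for all $x$, all $r\le1$ and some $\eps>0$. If $b=0$ or $\int_0^1N(r)^{-1}\,\frac{dr}r<\infty$, then \eqref{C2} holds.
\end{enumerate}
\end{lem}

\begin{proof}
Set $k(z):=M^{-1}$ if $|z-x_0|<\frac32$, and $k(z):=M^{-1}n(x_0,z-x_0)$ otherwise. Let $x\in B$. In the first case $|z-x|\le2$, and so $k(z)\le n(x,z-x)\le M^2|z-x|^{-m}k(z)$. In the second case $|z-x|\ge1$, and \eqref{tail} gives $k(z)\le n(x,z-x)\le M^2k(z)$. Since $\kappa\le c$ and $\int_{B^c}k\ge1/c$, this proves \eqref{C1}.

For $r\le R$ we have $N_r(x)\ge N(r)\ge N(r/R)\ge N(1)\ge1/c$. By \eqref{bdd} and the Cauchy--Schwarz inequality,
\[
v_r(x)\le M\quad\text{and}\quad|b_r(x)|\le M+\sqrt{MN_r(x)}\le c\sqrt{N_r(x)} .
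\]
This implies \eqref{crit-i}. In case \eqref{crit-ii} we have $b_r=b$, and we can take $\omega(s)=cR^{-1}(s^{\eps/2}+\|b\|_\infty/N(s))$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor-bk}]
After enlarging $M$, Lemma~\ref{crit} applies, and $N(r)\ge r^{-\alpha}/c$ for $r\le1$. Hence \eqref{C1}--\eqref{C3} hold with $\Lambda=cR^{-m}$ and $\omega(s)=cR^{-1}s^{\alpha/2}$. It follows that $2^{i_0}\le cR^{-2/\alpha}$, and \eqref{const} gives the bound for $C$. The kernels \eqref{bk} correspond to $m=d+\beta$.
\end{proof}

It remains to construct the counterexamples. The building block is a function with a ridge along the hyperplane $\{x_2=0\}$. The ridge becomes higher and thinner in the direction of $x_1$, fast enough to make up for the jumps which leave it. When \eqref{test} fails, the ridge does not blow up at a finite distance.

\begin{lem}\label{ridge}
In the situation of Theorem~\ref{sharp}, assume that \eqref{test} fails. For every $\eps\in(0,1)$ there are $\eta\in(0,\eps)$ and $c^*>0$ with the following property. For each $L>0$ there exist a continuous coefficient $b$ resp.\ $Q$, which vanishes for $|x_2|\ge\eta$ and satisfies $|b|\le\eps$ resp.\ $\tr Q\le\eps$, and a function $f\in C_c^2(\R^d)$ such that
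\begin{enumerate}
\item\label{r-i} $f(0)\ge L$ and $0\le f(x)\le|x_2|^{-1/2}$,
\item\label{r-ii} $|\nabla f|+|\nabla^2f|+|Jf|\le c^*$ on $B(0,2)\cap\{|x_2|\ge\eta/2\}$,
\item\label{r-iii} $Af=0$ on $B(0,2)\cap\{|x_2|\le\eta/2\}$.
\end{enumerate}
\end{lem}

\begin{proof}
A regularly varying $N$ of negative index satisfies \eqref{test}. So $N$ is slowly varying, and Lemma~\ref{slow} applies. Put $K:=8/\eps$, and let $\eta<\eps$ be so small that
\begin{equation}\label{eta}
KrN(r)^\theta\le1\qquad\text{for }r\le2\eta .
\end{equation}
The constants $c$ below depend only on $d$ and $j$. For $\rho_0:=\min\{\eta,L^{-2}\}$ let $\rho$ solve
\[
\rho'=-g\rho,\qquad g:=KN(\rho)^\theta,\qquad\rho(-5)=\rho_0 .
\]
Since \eqref{test} fails, $\rho$ does not reach $0$ in finite time. It is therefore a positive, decreasing $C^2$-function on $[-5,5]$. By Lemma~\ref{slow},
\[
g'=\theta g^2\,\frac{-\rho N'(\rho)}{N(\rho)}\in[0,cg^2].
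\]
Together with \eqref{eta} this gives $|\rho'|\le1$ and $|\rho\rho''|=\rho^2|g^2-g'|\le c$. Define
\[
s(x):=\big(\rho(x_1)^2+x_2^2\big)^{1/2},\qquad f:=\zeta\,s^{-1/2},
\]
where $\zeta\in C_c^\infty(B(0,5))$, $0\le\zeta\le1$ and $\zeta=1$ on $B(0,4)$. Then \eqref{r-i} holds. On $B(0,4)$ we have $|\nabla s|\le1$ and $|\nabla^2(s^2)|\le c$, and hence $|\nabla f|\le s^{-3/2}$ and $|\nabla^2f|\le cs^{-5/2}$.

\textbf{Step 1:} For $x\in B(0,3)$ and $s=s(x)$,
\begin{equation}\label{Jf}
|Jf(x)+N(s/4)f(x)|\le cD(s)f(x).
\end{equation}
If $|y|<s/4$, then $x+y\in B(0,4)$ and $s(x+y)\ge\frac34s$. By Taylor's formula these jumps contribute at most $cs^{-5/2}\int_{|y|<s/4}|y|^2j(|y|)\,dy\le cD(s)f(x)$ to the left-hand side. For the other jumps the gradient term vanishes by symmetry, and we have to bound the integral of $f(x+y)$. By \eqref{r-i} and the monotonicity of $j$,
\[
\int_{t\le|y|<2t}f(x+y)j(|y|)\,dy\le c\,j(t)\,t^{d-1/2}\le c\int_{t/2\le|y|<t}|y|^{-1/2}j(|y|)\,dy .
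\]
The sum over $t=2^is/4$, $i\ge0$, is at most $cs^{-1/2}D(s)$. This proves \eqref{Jf}.

On the set in \eqref{r-ii} we have $\eta/2\le s\le4$. So \eqref{r-ii} holds with a constant $c^*$ which depends on $\eta$ but not on $L$. On $W:=B(0,3)\cap\{|x_2|<\eta\}$ we have $s\le2\eta$. Decreasing $\eta$, independently of $L$, we obtain from \eqref{Jf}, Lemma~\ref{slow} and slow variation that
\begin{equation}\label{sign}
0\le-Jf\le2N(s)f\qquad\text{on }W.
\end{equation}

\textbf{Step 2:} The vector field $w(x):=(1/g(x_1),-x_2,0,\dots,0)$ satisfies
\begin{equation}\label{w}
w\cdot\nabla f=\frac f2,\qquad w\cdot(\nabla^2f)w\ge\frac f4,\qquad N(s)^\theta|w|\le\frac2K\qquad\text{on }W.
\end{equation}
The first identity follows from $w\cdot\nabla(s^2)=-2s^2$. Differentiating it along $w$, we get
\[
\frac f4=w\cdot(\nabla^2f)w-\frac{g'}{g^3}\,\partial_1f+x_2\,\partial_2f .
\]
As $g'\ge0$, $\partial_1f\ge0$ and $x_2\partial_2f\le0$, the second claim follows. Finally, $\rho\le s$ and \eqref{eta} give $N(s)^\theta|w|\le N(\rho)^\theta/g+sN(s)^\theta\le2/K$.

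\textbf{Conclusion:} Let $\xi:\R^d\to[0,1]$ be continuous, compactly supported in $W$, and equal to $1$ on the set in \eqref{r-iii}. In the cases (a) and (b), respectively, set
\[
b:=\xi\,\frac{-Jf}{w\cdot\nabla f}\,w,\qquad Q:=\xi\,\frac{-2Jf}{w\cdot(\nabla^2f)w}\,ww^\top .
\]
These coefficients are continuous, and \eqref{r-iii} holds. By \eqref{sign} and \eqref{w}, $Q$ is positive semi-definite, $|b|\le4N(s)|w|\le8/K=\eps$ in case (a), and $\tr Q\le16N(s)|w|^2\le64/K^2\le\eps$ in case (b).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{sharp}]
By monotonicity $j(2)\le j(r)\le cr^{-d-2}$ for $r\le2$, and \eqref{tail} holds. Assume \eqref{test}. In case (b), or if $N$ has negative index, Lemma~\ref{crit}\eqref{crit-i} applies. Otherwise we are in case (a) and $N$ is slowly varying. Then $v_r\le cr$ by Lemma~\ref{slow}, and Lemma~\ref{crit}\eqref{crit-ii} applies. So \eqref{C1} and \eqref{C2} hold, and Theorem~\ref{main} gives the Harnack inequality.

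Now assume that \eqref{test} fails, and fix $\eps\in(0,1)$. For $i\ge1$ apply Lemma~\ref{ridge} with $\eps_i:=2^{-i-2}\eps$ to get $\eta_i$ and $c_i^*$, and choose $L_i:=i(1+c_i^*)$. Translate the resulting function and coefficient by $z_i:=2^{-i}e_2$, and call the translated function $f_i$. The translated coefficients are supported in the disjoint slabs $\{|x_2-2^{-i}|<2^{-i-2}\}$. Their sum converges uniformly, so it is continuous and bounded by $\eps$. Let $A$ be the operator with this coefficient. It has an associated process, cf.\ Section~\ref{def}, and we fix any such process. Parts \eqref{r-ii} and \eqref{r-iii} of Lemma~\ref{ridge} show that
\[
|Af_i|\le c_i^*\qquad\text{on }B(0,1).
\]
Let $B=B(0,R)$ with $R\le\frac12$. Every jump of size at least $1$ leaves $B$, so $\E^x\tau_B\le1/N(1)$ by \eqref{ls}. The functions $h_i(x):=\E^xf_i(X_{\tau_B})$ are non-negative, bounded and regular harmonic in $B$. Dynkin's formula gives $|h_i-f_i|\le c_i^*/N(1)$, and therefore
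\[
h_i(z_i)\ge i(1+c_i^*)-\frac{c_i^*}{N(1)},\qquad h_i\big(-\tfrac R4e_2\big)\le\frac2{\sqrt R}+\frac{c_i^*}{N(1)} .
\]
Since $z_i\to0$, no constant $C$ satisfies \eqref{harnack} for all $h_i$.
\end{proof}

\section{Examples}\label{ex}

We begin with operators whose leading part is degenerate or of varying order.

\begin{bsp}
Let $b$ and $Q$ be bounded and measurable. Corollary~\ref{cor-bk}, and with it Theorems~\ref{main}, \ref{visc} and~\ref{para}, applies in the following cases.
\begin{enumerate}
\item $A=b\cdot\nabla+\frac12\tr(Q\nabla^2)-(-\Delta)^{\alpha/2}$ with any $\alpha\in(0,2)$. This includes $Q=0$ and $\alpha<1$, where the drift is of higher order than the non-local part.
\item $n(x,y)=|y|^{-d-a(x,y)}$ for $|y|\le2$ and $n(x,y)=|y|^{-d-1}$ for $|y|>2$, where $a$ is any Borel function with values in a compact subset of $(0,2)$.
\end{enumerate}
\end{bsp}

For symmetric kernels the lower bound need not be singular.

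\begin{bsp}\label{ex-sym}
Let $b=0$, $Q=0$ and $n(x,y)=n(x,-y)$. Assume \eqref{bdd}, \eqref{tail} and
\[
M^{-1}\le n(x,y)\le M|y|^{-d-\beta},\qquad0<|y|\le2,
\]
for some $\beta\in(0,2)$. Then $v_r\le cr^{2-\beta}$, so Theorems~\ref{main} and~\ref{visc} hold for $R\le\frac12$ by Lemma~\ref{crit}\eqref{crit-ii}. The jump intensity may be finite at some points and of order $\beta$ at others.
\end{bsp}

Kernels of order zero, such as $n(x,y)\asymp|y|^{-d}(1+|y|)^{-1}$, were studied by Kassmann \& Mimica \cite{KM}, who estimated the modulus of continuity of harmonic functions. Scale invariant Harnack inequalities are known for isotropic L\'evy processes of this type \cite{GK,KiM}. Theorem~\ref{main} yields them for measurable coefficients.

\begin{kor}\label{ex-scale}
Let $b=0$, $Q=0$ and $M^{-1}j(|y|)\le n(x,y)=n(x,-y)\le Mj(|y|)$, where $j>0$ is non-increasing, $j(r)\le Mj(2r)$ for $r\le2$, $j(r)\le Mj(r+1)$ for $r\ge1$, and
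\[
\int_{|y|<r}|y|^2j(|y|)\,dy\le Mr^2\int_{|y|\ge r}j(|y|)\,dy<\infty,\qquad r\le1 .
\]
Then Theorems~\ref{main} and~\ref{visc} hold for all $R\le\frac12$ with a constant $C=C(d,M)$.
\end{kor}

\begin{proof}
Put $m:=\log_2M$ and $k(z):=M^{-1}j(|z-x_0|+R)$. The two growth conditions give
\[
j(t)\le c\max\{1,R/t\}^m\,j(t+2R),\qquad t>0 .
\]
For $x\in B$ we have $|z-x|\le|z-x_0|+R\le|z-x|+2R$, and the pointwise bounds in \eqref{C1} follow. Moreover, $\int_Bk\le cR^dj(R)\le cR^dj(3R)\le c\int_{B^c}k$. Finally $b_r=0$ and $v_r\le M^3r^2N_r$, so \eqref{C2} holds with $\omega(s)=M^{3/2}s$.
\end{proof}

The thresholds in Theorem~\ref{sharp} lie on a logarithmic scale.

\begin{bsp}
Let $d\ge2$, and let $j$ be as in Theorem~\ref{sharp} with $j(r)=r^{-d}|\log r|^\gamma$ for small $r$, where $\gamma>-1$. Then $N(r)\sim c|\log r|^{1+\gamma}$. The Harnack inequality for $J$ survives the addition of every bounded drift if and only if $\gamma>0$. It survives the addition of every bounded diffusion part if and only if $\gamma>1$.
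\end{bsp}

Finally, we return to the pure jump operators of Bass \& Kassmann.

\begin{bsp}\label{ex-zero}
Let $d\ge2$ and $j(r)=r^{-d}(1+r)^{-1}$, so that \eqref{test} fails for $\theta=1$. Take $b$ and $f_i$ from the proof of Theorem~\ref{sharp}, and let $\tilde A$ be the operator \eqref{op} with zero drift, zero diffusion matrix and kernel
\[
n(x,y):=j(|y|)-\frac{b(x)\cdot y}{\int_{|z|<1}z_1^2\,dz}\,\I_{(0,1)}(|y|).
\]
If $\|b\|_\infty$ is small, then $\frac12j(|y|)\le n(x,y)\le2j(|y|)$. Since the perturbation is odd in $y$,
\[
|\tilde Af_i(x)-b(x)\cdot\nabla f_i(x)-Jf_i(x)|\le c\int_{|y|<1}f_i(x+y)\,dy\le c
\]
uniformly in $i$ and $x$. Hence $|\tilde Af_i|\le c_i^*+c$ on $B(0,1)$, and the proof of Theorem~\ref{sharp} shows that the Harnack inequality fails for $\tilde A$. Thus Corollary~\ref{cor-bk} is false for $\alpha=0$, and symmetry cannot be dropped in Example~\ref{ex-sym} or in Corollary~\ref{ex-scale}.
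\end{bsp}

\appendix
\section{}

\begin{proof}[Proof of Lemma~\ref{slow}]
By slow variation there is $r_0\in(0,1)$ such that $N(r/2)\le2^{1/4}N(r)$ for $r\le r_0$. Hence
\begin{equation}\label{potter}
N(2^{-i}r)\le2^{i/4}N(r),\qquad r\le r_0,\ i\ge0.
\end{equation}
As $N$ is positive and decreasing, we get $N(r)\le cr^{-1/4}$ and $N(r/2)\le cN(r)$ for $r\le1$. Since $j$ is continuous and non-increasing, $N$ is continuously differentiable and
\[
0\le-rN'(r)=c(d)\,r^dj(r)\le cN(r/2)\le cN(r).
\]
Moreover, $\int_{|y|<r}|y|^2j(|y|)\,dy\le\int_0^r2tN(t)\,dt\le cr$. This proves the first part. For the second part we decompose into the annuli $\{2^is\le|y|<2^{i+1}s\}$:
\[
\frac{D(s)}{N(s)}\le4\sum_{i\in\mathds{Z}}2^{-|i|/2}\,\frac{N(2^is)-N(2^{i+1}s)}{N(s)} .
\]
Each quotient tends to $0$ as $s\to0$. For $s\le r_0$ it is at most $2^{|i|/4}$, by \eqref{potter} and monotonicity. The claim follows by dominated convergence.
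\end{proof}

\end{document}
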